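\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\iu}{\mathrm{i}}
\DeclareMathOperator{\pardeg}{pardeg}
\DeclareMathOperator{\Par}{Par}

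\title{Compact components of relative $\SL(N,\RR)$-character varieties\\ of punctured spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a relative $\SL(N,\RR)$-character variety of a punctured sphere, with generic semisimple monodromy, can have a compact component of positive dimension if and only if $N$ is even. When the non-real eigenvalues of the monodromy are simple, we classify these components: they are complex projective spaces, governed by a rigidity condition on the multiplicities and one inequality on the arguments of the eigenvalues. A parallel classification holds for $\SL(r,\HH)$. This determines which real forms of $\SL(N,\CC)$ admit such components. The new components are not totally non-hyperbolic, and for $\SL(4,\RR)$ we find one which consists entirely of Zariski-dense, discrete and faithful representations.
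\end{abstract}

\noindent\textbf{Keywords.} Character varieties, parabolic Higgs bundles, rigid local systems, Anosov representations.

\noindent\textbf{2020 Mathematics Subject Classification.} 14M35, 14H60, 22E40.

\tableofcontents

\section{Introduction}

Let $\Sigma_{0,s}$ be the sphere with $s\geqslant3$ punctures and let $G$ be a real reductive Lie group. For $h=(h_1,\dots,h_s)\in G^s$, the relative character variety $\XX_h(\Sigma_{0,s},G)$ parametrizes the representations of $\pi_1(\Sigma_{0,s})$ whose monodromy at the $j$-th puncture is conjugate to $h_j$. Rigid local systems give isolated points in these spaces. Compact components of positive dimension, for non-compact $G$, are much harder to find.

R. Benedetto and W. Goldman \cite{BG} found the first ones, for $\SL(2,\RR)$ and $s=4$. B. Deroin and N. Tholozan \cite{DT} showed that for every $s$ the \emph{supra-maximal} representations into $\mathrm{PSL}(2,\RR)$ form components homeomorphic to $\CC P^{s-3}$, and G. Mondello \cite{Mon} described them by parabolic Higgs bundles. N. Tholozan and J. Toulisse \cite{TT} constructed compact components for $\SU(p,q)$, $\mathrm{Sp}(2n,\RR)$ and $\mathrm{SO}^*(2n)$. Y. Feng and J. Zhang \cite{FZ} treated $\mathrm{SO}_0(2,q)$, the last classical Hermitian family. C. Wu \cite{Wu} obtained compact components for $\mathrm{U}(p,q)$ as spaces of local systems of minimal energy.

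In these works the monodromy is non-hyperbolic and the components consist of variations of Hodge structure. This mechanism needs a compact Cartan subgroup, so it does not apply to $\SL(N,\RR)$ for $N\geqslant3$, or to $\SL(r,\HH)$ for $r\geqslant2$. In real rank one, pairs of pants with loxodromic boundary give further compact examples; see \cite[Theorem 5.1]{Will}. For $\SL(N,\RR)$ with $N\geqslant3$ we know of no example in the literature. In this article we show that compact components exist for these groups too, and we classify them.

Let $G$ be $\GL(N,\RR)$ or $\GL(N/2,\HH)$, viewed inside $\GL(N,\CC)$. Let the $h_j$ be semisimple with $\prod\det h_j=1$. As usual, $h$ is \textbf{generic} if for $0<u<N$ no choice of $u$ eigenvalues of each $h_j$ has product $1$. It is \textbf{very generic} if moreover the moduli of the eigenvalues avoid finitely many hypersurfaces (Definition \ref{def:vg}).

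We call $h$ \textbf{even} if all its real eigenvalues have even multiplicity and all its non-real eigenvalues are simple. Then $N=2r$. Let $t$ be the total number of conjugate pairs of non-real eigenvalues, and let $2\nu$ be the total multiplicity of the negative eigenvalues. Halving each real multiplicity and counting each pair once gives $s$ partitions of $r$. We call $h$ \textbf{half-rigid} if these are the multiplicities of an irreducible rigid local system with semisimple local monodromy. Katz's algorithm \cite{Katz} decides this condition.

A \textbf{marking} is a choice of one eigenvalue $\xi_i$ in each of the $t$ pairs. Let $\theta_i\in(0,\pi)$ be the argument of $\xi_i$ modulo $\pi$. The marking is \textbf{supra-maximal} if
\begin{equation}\label{eq:supra}
\theta_1+\dots+\theta_t<\pi\qquad\text{and}\qquad \nu+\#\{i\mid \operatorname{Im}\xi_i<0\}\ \text{ is odd.}
\end{equation}

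\begin{theorem}\label{thm:real}
Let $h\in\GL(N,\RR)^s$ be generic, and let $\XX=\XX_h(\Sigma_{0,s},\GL(N,\RR))$.
\begin{itemize}
\item[(1)] If some $h_j$ has a real eigenvalue of odd multiplicity, in particular if $N$ is odd, then every compact component of $\XX$ is a point.
\item[(2)] If $h$ is even, then $\XX$ has at most one compact component of positive dimension. If it has one, then $h$ is half-rigid, $t\geqslant4$, there is a supra-maximal marking, and the component is homeomorphic to $\CC P^{t-3}$.
\item[(3)] Conversely, if $h$ is very generic, even and half-rigid, with $t\geqslant4$ and a supra-maximal marking, then this component exists.
\end{itemize}
\end{theorem}

For $N=2$ half-rigidity is automatic, and \eqref{eq:supra} is the condition of Deroin and Tholozan. For the quaternionic groups, $\SU(2)$ takes over the role of $\SL(2,\RR)$.

\begin{theorem}\label{thm:quat}
Let $h\in\GL(r,\HH)^s$ be generic and even. If $\XX_h(\Sigma_{0,s},\GL(r,\HH))$ has a compact component of positive dimension, then $h$ is half-rigid. If $h$ is very generic and half-rigid, the whole variety is compact. It is then homeomorphic to the space of conjugacy classes of tuples $(A_1,\dots,A_t)\in\SU(2)^t$ such that $A_i$ has the eigenvalue $\xi_i/|\xi_i|$ and $A_1\cdots A_t=(-1)^\nu$.
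\end{theorem}

The case where all real multiplicities are even but a non-real eigenvalue is repeated is not treated here. It is not needed for the following consequence.

\begin{corollary}\label{cor:forms}
Let $G$ be a real form of $\SL(N,\CC)$, $N\geqslant2$. There exist $s$ and a generic semisimple $h\in G^s$ such that $\XX_h(\Sigma_{0,s},G)$ has a compact component of positive dimension if and only if $G$ is not $\SL(N,\RR)$ with $N$ odd. Moreover, the following spaces occur as components all of whose representations are Zariski-dense:
\begin{itemize}
\item[(1)] $\CC P^{N-2}$, for $\SL(N,\RR)$ and $s=3$, for every even $N\geqslant4$;
\item[(2)] $\CC P^{s-3}$, for $\SL(2s-2,\RR)$, for every $s\geqslant4$.
\end{itemize}
\end{corollary}

The components of \cite{DT,TT,FZ} are \emph{totally non-hyperbolic}: the eigenvalues along every simple closed curve have modulus $1$. For $N\geqslant4$ the components of Theorem \ref{thm:real}(3) have peripheral eigenvalues of different moduli, so they contain no variation of Hodge structure. They can even consist of Anosov representations.

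\begin{theorem}\label{thm:anosov}
There is $h\in\SL(4,\RR)^3$ such that $\XX_h(\Sigma_{0,3},\SL(4,\RR))$ has a component homeomorphic to $\CC P^3$ in which every representation is Zariski-dense and $2$-Anosov, hence discrete and faithful.
\end{theorem}

As in \cite{Mon,TT,FZ}, we work with parabolic Higgs bundles. However, our Higgs fields are not nilpotent, and there is no $\CC^*$-action. What replaces it is a vanishing statement: on a compact component, the sheaf of self-adjoint endomorphisms commuting with a general Higgs field has no $\mathrm{H}^1$. This forces the spectral curve to be a doubled rational curve, on which the rank two picture of \cite{Mon} reappears. We use the spectral correspondence of \cite{BNR}. The description of quaternionic Higgs bundles by rank two bundles on the spectral curve is due, for closed surfaces and smooth spectral curves, to N. Hitchin and L. Schaposnik \cite{HS}.

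\paragraph{Structure of the article} Section \ref{sec:pre} collects the facts we need on character varieties and parabolic Higgs bundles. Section \ref{sec:spec} translates our Higgs bundles into sheaves on spectral curves. In Section \ref{sec:cc} we prove Theorems \ref{thm:real} and \ref{thm:quat}. Corollary \ref{cor:forms} and Theorem \ref{thm:anosov} are proved in Section \ref{sec:rep}.

\section{Preliminaries}\label{sec:pre}

\subsection{Character varieties}

Write $\Gamma=\pi_1(\Sigma_{0,s})=\langle c_1,\dots,c_s\mid c_1\cdots c_s=1\rangle$. Let $h$ be generic, and let $m_{j,\xi}$ be the multiplicity of the eigenvalue $\xi$ of $h_j$. Every representation of type $h$ is irreducible over $\CC$. By \cite{HLR}, $\XX_h(\Sigma_{0,s},\GL(N,\CC))$ is empty or a complex manifold of dimension
\begin{equation}\label{eq:dim}
2n=(s-2)N^2-\sum_{j,\xi}m_{j,\xi}^2+2 .
\end{equation}
The fixed locus of complex conjugation is a manifold of real dimension $2n$. It is the disjoint union of two open subsets, the character varieties for $\GL(N,\RR)$ and for $\GL(N/2,\HH)$.

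Suppose that $\det h_j=1$ for all $j$. Then the character varieties for $\SL(N,\RR)$ with these eigenvalues together form a covering, of degree at most two, of the one for $\GL(N,\RR)$. Those for $\SL(r,\HH)$ and $\GL(r,\HH)$ agree. Since $\CC P^{n}$ is simply connected, our results pass to the special linear groups.

A \textbf{block} $b$ of $h_j$ is a real eigenvalue or a conjugate pair of non-real eigenvalues. Its \textbf{size} $n_b$ is its total multiplicity, and $\ell_b$ denotes the logarithm of its modulus. Thus $\sum_b n_b\ell_b=0$, summing over the blocks of all the $h_j$.

\begin{definition}\label{def:vg}
A generic tuple $h$ is \textbf{very generic} if
\begin{itemize}
\item[(G1)] distinct blocks of the same $h_j$ have distinct moduli;
\item[(G2)] if integers $0\leqslant v_b\leqslant n_b$ satisfy $\sum_bv_b\ell_b=0$, and the sum of the $v_b$ over the blocks of $h_j$ does not depend on $j$, then $(v_b)$ is proportional to $(n_b)$.
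\end{itemize}
\end{definition}

\begin{lemma}\label{lem:gen}
Let $h$ be generic.
\begin{itemize}
\item[(1)] The greatest common divisor $k$ of all the sizes $n_b$ is $2$ if every real eigenvalue has even multiplicity, and is $1$ otherwise.
\item[(2)] An arbitrarily small change of the $\ell_b$ makes $h$ very generic. Under a small change, each compact component deforms to a diffeomorphic compact component.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Suppose an odd prime $p$ divides $k$, and take $m_{j,\xi}/p$ copies of each eigenvalue. Their product is a real $p$-th root of unity, so it is $1$. If $4$ divides $k$, take $m_{j,\xi}/2$ copies. Their product is positive and has square $1$. Both contradict genericity, so $k\leqslant2$. Non-real blocks have even size, and (1) follows.

(2) Conditions (G1) and (G2) remove finitely many proper subspaces from the hyperplane $\sum n_b\ell_b=0$. At an irreducible representation, the differential of the product map on the conjugacy classes is onto $\mathfrak{sl}_N$. Hence the character varieties, as the $\ell_b$ vary, are the fibres of a submersion. A compact component of one fibre of a submersion deforms to the nearby fibres.
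\end{proof}

\subsection{Parabolic Higgs bundles}

Let $X=\CC P^1$, with canonical bundle $K$ and divisor of punctures $D=x_1+\dots+x_s$. We take parabolic weights in $(-1/2,1/2]$. The parabolic degree is the degree plus the sum of the weights, and parabolic maps do not decrease weights.

We consider parabolic Higgs bundles $(E,\Phi)$ whose residues act on the graded fibres diagonalizably, with real eigenvalues. To a graded piece of weight $a$ on which the residue is $\ell$ we attach the number $\xi=e^{\ell+2\pi\iu a}$. We say that $(E,\Phi)$ has \textbf{type $h$} if these numbers at $x_j$ are the eigenvalues of $h_j$, with multiplicity. Let $\MM(h)$ be the moduli space of stable Higgs bundles of type $h$ and parabolic degree $0$.

The next statement is the non-abelian Hodge correspondence of C. Simpson \cite{Sim90}; see \cite{BB,BGM} for moduli spaces and real forms. We have fixed the orientation and rescaled the Higgs field by a universal constant.

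\begin{proposition}\label{prop:NAH}
For generic $h$, the space $\MM(h)$ is a complex manifold homeomorphic to $\XX_h(\Sigma_{0,s},\GL(N,\CC))$. Complex conjugation corresponds to the holomorphic involution $\iota(E,\Phi)=(E^*,\Phi^{\mathrm t})$. A fixed point carries a non-degenerate parabolic bilinear form $Q$ for which $\Phi$ is self-adjoint. This form is symmetric for $\GL(N,\RR)$ and skew for $\GL(N/2,\HH)$.
\end{proposition}

Under (G1), the residue splits $(E,\Phi)$ near $x_j$. In a local coordinate $z$,
\begin{equation}\label{eq:split}
E=\bigoplus_bE_b,\qquad \Phi|_{E_b}=\Big(\frac{\ell_b}{z}+\psi_b\Big)\mathrm dz .
\end{equation}
On a real block there is a single weight, $0$ or $1/2$, and $\psi_b$ is holomorphic. On a non-real block the weights are $\pm a$ with $0<a<1/2$, and $\psi_b$ has at most a simple pole, with nilpotent residue. If $Q$ is present, the splitting is orthogonal and the flag in a non-real block is isotropic. On a block of weight $1/2$, the form $Q$ is $z$ times a non-degenerate form.

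\subsection{The deformation complex}

Let $(E,\Phi)$ and $(E',\Phi')$ have ranks $u,u'$ and splittings \eqref{eq:split} with the same $\ell_b$. Let $\Par(E,E')$ be the sheaf of parabolic maps. Let $\Par_0(E,E')$ be the subsheaf of maps which induce zero between graded pieces carrying the same $\xi$. Define
\[
C(E,E')=\big[\Par(E,E')\longrightarrow\Par_0(E,E')\otimes K(D)\big],\qquad f\longmapsto\Phi'f-f\Phi,
\]
and let $\ZZ(E,E')$ and $\QQ(E,E')$ be its kernel and cokernel. The hypercohomology $\Hy^1(C(E,E))$ is the tangent space to the moduli space, and $\Hy^1(C(E,E'))$ classifies the extensions of $E$ by $E'$ with diagonalizable graded residue; see \cite{Yok,BB}. There is an exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow \mathrm H^1(\ZZ(E,E'))\longrightarrow\Hy^1(C(E,E'))\longrightarrow \mathrm H^0(\QQ(E,E'))\longrightarrow0 .
\end{equation}

Near a puncture, the differential is an isomorphism on the part of the complex between distinct blocks. On the part between equal blocks, the trace identifies $\Par_0(E,E')\otimes\OO(D)$ with the dual of $\Par(E',E)$. Therefore
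\begin{equation}\label{eq:dual}
\QQ(E,E')/\text{torsion}\ \cong\ \ZZ(E',E)^*\otimes K .
\end{equation}
By Serre duality, $\Hy^2(C(E,E'))=\mathrm H^0(\ZZ(E',E))^*$, and we obtain a surjection
\begin{equation}\label{eq:surj}
\Hy^1(C(E,E'))\longrightarrow \mathrm H^0(\ZZ(E',E)^*\otimes K)=\mathrm H^1(\ZZ(E',E))^* .
\end{equation}
A class is in the kernel of \eqref{eq:surj} exactly when the corresponding extension splits at the generic point of $X$. Finally, if $m,m'$ are the multiplicities of the two types, Riemann--Roch gives
\begin{equation}\label{eq:chi}
\chi(C(E,E'))=(2-s)uu'+\sum_{j,\xi}m_{j,\xi}m'_{j,\xi}.
\end{equation}

\subsection{Some auxiliary results}

\begin{proposition}[{\cite[Chapter 1]{Katz}, \cite[Theorem 1.5]{CB}}]\label{prop:rigid}
Let $(\beta_b)$ be $s$ partitions of $r$. They are the multiplicities of an irreducible rigid local system with semisimple local monodromy if and only if $(s-2)r^2-\sum\beta_b^2+2=0$ and some irreducible local system with semisimple local monodromy has these multiplicities. In that case, each generic choice of eigenvalues with these multiplicities is realized by exactly one local system.
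\end{proposition}

A projective curve with planar singularities lies on a smooth surface \cite{KA}. So the following theorem of C. Rego applies to it.

\begin{proposition}[\cite{Rego}]\label{prop:rego}
On an integral projective curve with planar singularities, every torsion-free sheaf is a flat limit of locally free sheaves.
\end{proposition}

\begin{lemma}\label{lem:order}
Let $Y\to X$ be a finite map from a smooth connected curve, and let $\mathcal A\subset\OO_Y$ be an $\OO_X$-subalgebra of finite colength. If $\mathrm H^1(\mathcal A)=0$, then $\mathcal A=\OO_Y$ and $Y\cong\CC P^1$.
\end{lemma}

\begin{proof}
We have $1=\chi(\mathcal A)=1-g(Y)-\operatorname{length}(\OO_Y/\mathcal A)$.
\end{proof}

\section{Parabolic Higgs bundles via spectral curves}\label{sec:spec}

Throughout this section $h$ is very generic.

\subsection{The characteristic polynomial}

\begin{lemma}\label{lem:factor}
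Let $(E,\Phi)\in\MM(h)$. If $k=1$, the characteristic polynomial of $\Phi$ is irreducible over $\CC(X)$. If $k=2$, it is irreducible or a product of two irreducible factors of degree $N/2$. In the latter case each factor has $n_b/2$ roots in each block $b$.
\end{lemma}

\begin{proof}
Take a monic factor, and let $v_b$ be the number of its roots in the block $b$ of \eqref{eq:split}. The sum of its roots is a meromorphic $1$-form with simple poles along $D$. The residue theorem gives $\sum v_b\ell_b=0$. By (G2), $(v_b)$ is an integer multiple of $(n_b/k)$.
\end{proof}

\begin{lemma}\label{lem:skew}
If $(E,\Phi)$ is a fixed point of $\iota$ and $Q$ is skew, then the characteristic polynomial is a square $P^2$ and $P(\Phi)=0$.
\end{lemma}

\begin{proof}
We work at the generic point of $X$. Let $P$ be irreducible and $F=\CC(X)[\lambda]/(P)$. On a one-dimensional $F$-vector space, a $\CC(X)$-bilinear form for which $\lambda$ is self-adjoint is symmetric. So no irreducible factor can be simple, and the characteristic polynomial is $P^2$. If $P(\Phi)\neq0$, then $Q(P(\Phi)\cdot,\cdot)$ is a non-zero skew form on the $F$-line $E/\ker P(\Phi)$. This is impossible for the same reason.
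\end{proof}

\subsection{The curve of an admissible polynomial}

For the rest of this section $h$ is even, so that $k=2$ and $N=2r$. Put
\[
\beta_b=n_b/2,\qquad d=(s-2)r^2-\sum_b\beta_b^2+2 .
\]
The $t$ non-real blocks have $\beta_b=1$, so \eqref{eq:dim} becomes
\begin{equation}\label{eq:n}
n=2d+t-3 .
\end{equation}

Consider monic polynomials $P$ of degree $r$ whose coefficients are sections of the powers of $K(D)$. We call $P$ \textbf{admissible} if near each puncture it factors as $\prod_bP_b$, where $P_b$ has degree $\beta_b$ and becomes a monic polynomial in $y$ with holomorphic coefficients after the substitution $\lambda=(\ell_b/z+y)\mathrm dz$. The proof of Lemma \ref{lem:factor} shows that such a $P$ is irreducible. If a Higgs bundle of type $h$ has characteristic polynomial $P^2$, then $P$ is admissible. Indeed $\psi_b$ is holomorphic on a real block, and its trace is holomorphic on a non-real block.

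Let $Y_P\to X$ be the curve $\{P=0\}$, with $y$ as the fibre coordinate on each block near the punctures. It is an integral projective curve of degree $r$ over $X$, with planar singularities. The non-real blocks give $t$ smooth points $y_1,\dots,y_t$ of $Y_P$ at which the projection is unramified. As in \cite{BNR}, the direct image gives the following correspondences.
\begin{itemize}
\item[(S1)] The Higgs bundles of type $h$ with $P(\Phi)=0$ are the torsion-free sheaves $V$ of rank two on $Y_P$, equipped with a line in each fibre $V_{y_i}$.
\item[(S2)] Fix a marking and write $\xi_i=|\xi_i|e^{2\pi\iu a_i}$ with $|a_i|<1/2$. A torsion-free sheaf $W$ of rank one on $Y_P$ gives a parabolic Higgs bundle of rank $r$. Its weight is $a_i$ at $y_i$, and is the weight prescribed by $h$ on each real block. We call $W$ a \textbf{half} for this marking.
\end{itemize}
The dual Higgs bundle $W^*$ of a half is a half for the conjugate marking. We put
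\[
\Ss_-=\ZZ(W^*,W),\qquad \Ss_+=\ZZ(W,W^*).
\]
By \eqref{eq:chi},
\begin{equation}\label{eq:chihalf}
\chi(C(W,W))=2-d,\qquad \chi(C(W^*,W))=2-d-t .
\end{equation}

\begin{lemma}\label{lem:genus}
If $P$ is admissible, then $Y_P$ has arithmetic genus $d/2$. The tuple $h$ is half-rigid if and only if $d=0$ and an admissible polynomial exists. In that case $P$ is unique and $Y_P\cong\CC P^1$.
\end{lemma}

\begin{proof}
Let $W$ be a line bundle on $Y_P$. Then $\Phi$ is cyclic at every point of $X\setminus D$, and so is each $\psi_b$ at the punctures. Hence $\QQ(W,W)$ is torsion-free and $\ZZ(W,W)=\OO_{Y_P}$. By \eqref{eq:ses}, \eqref{eq:dual} and \eqref{eq:chihalf}, we get $d=\dim\Hy^1(C(W,W))=2\dim\mathrm H^1(\OO_{Y_P})$.

Let $h'$ be the tuple of rank $r$ with eigenvalues $e^{\ell_b}$ of multiplicity $\beta_b$. It is generic by (G2). The characteristic polynomial of a point of $\MM(h')$ is admissible. Conversely, let $P$ be admissible. A line bundle of suitable degree on $Y_P$, with all weights zero, gives a point of $\MM(h')$; it is stable because $P$ is irreducible. The remaining claims now follow from Propositions \ref{prop:NAH} and \ref{prop:rigid}.
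\end{proof}

\begin{lemma}\label{lem:degree}
Suppose that $h$ is half-rigid, and fix a marking. For every half $W$, the sheaves $\Ss_\pm$ are line bundles on $Y_P\cong\CC P^1$, and
\[
\deg\Ss_-=2\pardeg W-\frac1\pi\sum_i\theta_i,\qquad \deg\Ss_++\deg\Ss_-=-t .
\]
There is a half with $\deg\Ss_-=-1$ and $\pardeg W<0$ if and only if the marking is supra-maximal. Such a half is unique.
\end{lemma}

\begin{proof}
Here $\deg$ is the degree on $Y_P$. The direct image lowers the degree of a line bundle by $r-1$, so
\begin{equation}\label{eq:pardeg}
\pardeg W=\deg W-(r-1)+\frac\nu2+\sum_ia_i .
\end{equation}
The same formula holds for $W^*$ with $-a_i$ in place of $a_i$. Since $\pardeg W^*=-\pardeg W$, we get $\deg W-\deg W^*=2\pardeg W-2\sum a_i$.

A parabolic map $W^*\to W$ must vanish at the $y_i$ with $a_i<0$. A parabolic map $W\to W^*$ must vanish at the other $y_i$. Moreover $\theta_i/\pi$ equals $2a_i$ if $a_i>0$, and $2a_i+1$ if $a_i<0$. This gives both formulas. Substituting \eqref{eq:pardeg}, we find
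\[
\deg\Ss_-=2\deg W-2(r-1)+\nu-\#\{i\mid a_i<0\}.
\]
So $\deg\Ss_-=-1$ can be solved, uniquely, exactly under the parity condition in \eqref{eq:supra}. For this solution $2\pi\pardeg W=\sum\theta_i-\pi$.
\end{proof}

\section{Compact components in $\MM(h)^\iota$}\label{sec:cc}

Until Section \ref{sec:proofs}, $h$ is very generic, and either $k=1$ or $h$ is even. The components of the fixed locus $\MM(h)^\iota$ are complex manifolds of dimension $n$.

\subsection{Construction of a compact component}

\begin{proposition}\label{prop:exist}
Suppose that $h$ is even and half-rigid, with $t\geqslant4$ and a supra-maximal marking. Let $W$ be the half of Lemma \ref{lem:degree}. Then the non-split extensions
\[
0\longrightarrow W\longrightarrow E\longrightarrow W^*\longrightarrow0
\]
form a component of $\MM(h)^\iota$ homeomorphic to $\CC P^{t-3}$, on which $Q$ is symmetric.
\end{proposition}

\begin{proof}
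Both $W$ and $W^*$ are line bundles on $Y_P$. As in Lemma \ref{lem:genus}, it follows that $\QQ(W^*,W)$ is torsion-free. We have $\Ss_-\cong\OO(-1)$ and $\Ss_+\cong\OO(1-t)$. By \eqref{eq:ses} and \eqref{eq:dual}, the map \eqref{eq:surj} is an isomorphism
\[
\Hy^1(C(W^*,W))\cong\mathrm H^1(\Ss_+)^*\cong\CC^{t-2}.
\]

Let $e$ be a non-zero class and let $E_e$ be the corresponding extension. It has type $h$ and parabolic degree $0$. It is non-split at the generic point of $X$, so its generic fibre is the module $\CC(X)[\lambda]/(P^2)$. Hence $P(\Phi)\neq0$, and $W$ is the only proper non-zero invariant subbundle. Since $\pardeg W<0$, the Higgs bundle $E_e$ is stable. The automorphisms of $W$ are scalars, so $E_e$ determines $e$ up to a scalar.

The dual of $E_e$ is again an extension of $W^*$ by $W$. Up to sign, its class is obtained from $e$ by transposition. Transposition acts trivially on $\Ss_+$, whose sections are symmetric forms by the proof of Lemma \ref{lem:skew}. So $E_e^*\cong E_e$. By Lemma \ref{lem:skew}, the form $Q$ is symmetric.

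We have constructed a continuous injection $\CC P^{t-3}\to\MM(h)^\iota$. By \eqref{eq:n}, the two manifolds have the same dimension. The image is open by invariance of domain, and it is compact and connected.
\end{proof}

\subsection{A vanishing theorem}

Now let $L$ be any compact component of $\MM(h)^\iota$, with $n\geqslant1$. The coefficients of the characteristic polynomial are holomorphic functions on $L$ with values in vector spaces, so they are constant. By Lemma \ref{lem:factor}, there are four cases for the characteristic polynomial.
\begin{itemize}
\item[(A)] It is irreducible.
\item[(B)] It is $P_1P_2$, with $P_1\neq P_2$ irreducible.
\item[(C)] It is $P^2$, and $P(\Phi)=0$ everywhere on $L$.
\item[(D)] It is $P^2$, and $P(\Phi)\neq0$ on a dense open subset $L^\circ\subset L$.
\end{itemize}
In the first three cases we put $L^\circ=L$. If $k=1$, only (A) is possible. If $Q$ is skew, only (C) is possible.

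For $(E,\Phi)\in L$, write $\ZZ=\ZZ(E,E)=\ZZ^+\oplus\ZZ^-$ for the decomposition into self-adjoint and skew-adjoint endomorphisms. By stability, $\mathrm H^0(\ZZ)=\CC$.

\begin{proposition}\label{prop:vanish}
At every point of $L^\circ$ we have $\mathrm H^1(\ZZ^+)=0$.
\end{proposition}

\begin{proof}
The involution $\iota$ acts on variations of the Higgs field by taking adjoints. Taking invariants in \eqref{eq:surj}, we obtain a surjection
\[
T_{(E,\Phi)}L\longrightarrow\mathrm H^0\big((\ZZ^+)^*\otimes K\big)=\mathrm H^1(\ZZ^+)^* .
\]
In a local trivialization, the image of a tangent vector is the functional $f\mapsto\operatorname{tr}(f\dot\Phi)$. We show that it is zero.

Let $(E_\tau,\Phi_\tau)$ be a curve in $L^\circ$ through $(E,\Phi)$. Choose a general point $x\in X$. For $x'$ near $x$ and small $\tau$, the matrices $\Phi_\tau(x')$ and $\Phi(x')$ have the same eigenvalues and the same Jordan blocks. In case (D) this holds because $P(\Phi_\tau)(x')$ keeps its maximal possible rank $r$. So these matrices are conjugate, and $\dot\Phi(x')$ is a commutator with $\Phi(x')$. Therefore $\operatorname{tr}(f\dot\Phi)=0$ near $x$ for every $f$ commuting with $\Phi$. A section of a vector bundle on $X$ which vanishes on an open set is zero.
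\end{proof}

\subsection{Reduced spectral curves}

\begin{proposition}\label{prop:AB}
Cases (A) and (B) do not occur.
\end{proposition}

\begin{proof}
In both cases $\ZZ$ is generated by $\Phi$ at the generic point of $X$. So $\ZZ=\ZZ^+$ and $\mathrm H^1(\ZZ)=0$. We show that $L$ is countable, which contradicts $n\geqslant1$.

In case (A), $\ZZ$ is a subalgebra of finite colength of $\OO_Y$, where $Y$ is the normalization of the spectral curve. By Lemma \ref{lem:order}, $\ZZ=\OO_Y$ and $Y\cong\CC P^1$. The bundle $E$ and all the subsheaves of its parabolic filtration are $\ZZ$-modules. They are therefore line bundles on $Y$, which differ by divisors supported over $D$. The Higgs field is multiplication by the tautological form. There are countably many such data.

In case (B), $h$ is even, and $\ZZ$ has finite colength in $\OO_{Y_1}\oplus\OO_{Y_2}$, where $Y_i$ is the normalization of $\{P_i=0\}$. Since $\mathrm H^1(\ZZ)=0$, both curves are rational. Since $\chi(\ZZ)=1$, the colength is $1$. As $\ZZ$ contains no non-trivial idempotent, it is the structure sheaf of the nodal curve obtained by gluing a point of $Y_1$ to a point of $Y_2$. These points lie over $D$ or over a zero of the resultant of $P_1$ and $P_2$, so there are finitely many such curves.

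On a union of two lines there are countably many torsion-free sheaves of rank one on each component. So there are countably many possibilities for $(E,\Phi)$ without its flags. Its automorphism group is $\CC^*$ or $(\CC^*)^2$, and consists of self-adjoint elements. Two forms $Q$ differ by an element of this group. That element is a square, so $Q$ is unique up to isomorphism. Finally, each flag is one of the two isotropic lines in a plane.
\end{proof}

\subsection{Doubled spectral curves}

In cases (C) and (D) the tuple $h$ is even and $P$ is admissible.

\begin{proposition}\label{prop:C}
In case (C), the tuple $h$ is half-rigid and $Q$ is skew.
\end{proposition}

\begin{proof}
Let $Z\subset\MM(h)$ be the closed analytic subset where $P(\Phi)=0$. Let $U\subset Z$ be the Zariski open subset where the sheaf $V$ of (S1) is locally free. By Proposition \ref{prop:rego}, $U$ is dense in $Z$: the lines at the smooth points $y_i$ extend to any deformation of $V$, and stability is an open condition.

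At a point of $U$, the sheaf $\ZZ$ consists of the endomorphisms of $V$ preserving the lines. So $U$ has dimension $\dim\mathrm H^1(\ZZ)$ there. By \eqref{eq:ses} and \eqref{eq:surj}, this number is at most $n$. It follows that $\dim(Z\setminus U)<n$. As $L\subset Z$ has dimension $n$, it contains a point of $U$.

At this point, half the trace over $Y_P$ splits the inclusion $\OO_{Y_P}\subset\ZZ^+$. Proposition \ref{prop:vanish} gives $\mathrm H^1(\OO_{Y_P})=0$. By Lemma \ref{lem:genus}, $h$ is half-rigid and $Y_P\cong\CC P^1$.

Suppose that $Q$ is symmetric. By duality for the finite map $Y_P\to X$, it comes from an everywhere non-degenerate symmetric form on $V$ with values in a line bundle. The isotropic lines of this form define an unramified double cover of $\CC P^1$. So $V$ is the direct sum of two isotropic line bundles. The flag at each $y_i$ is isotropic, hence is one of the two summands. Thus $(E,\Phi)$ is decomposable, which contradicts stability.
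\end{proof}

\begin{proposition}\label{prop:D}
In case (D), the tuple $h$ is half-rigid, $t\geqslant4$, and $L$ is the component given by Proposition \ref{prop:exist} for some supra-maximal marking.
\end{proposition}

\begin{proof}
Let $(E,\Phi)\in L^\circ$ and $W=\ker P(\Phi)$. With the induced parabolic structure, $W$ is a half for some marking. The operator $P(\Phi)$ is self-adjoint and its image is generically $W$, so $W=W^\perp$. Hence $E$ is an extension of $W^*$ by $W$, which is non-split at the generic point of $X$.

The generic fibre of $\ZZ$ is $\CC(X)[\lambda]/(P^2)$. So $\ZZ=\ZZ^+$ and $\mathrm H^1(\ZZ)=0$. Restriction to $W$ gives an exact sequence
\[
0\longrightarrow\Ss_-\longrightarrow\ZZ\longrightarrow\mathcal A\longrightarrow0 ,
\]
where $\mathcal A$ is a subalgebra of finite colength of $\OO_Y$, and $Y$ is the normalization of $Y_P$. Since $\mathrm H^1(\mathcal A)=0$, Lemma \ref{lem:order} shows that $\mathcal A=\OO_Y$ and $Y\cong\CC P^1$. Consequently $W$, $W^*$ and $\Ss_\pm$ are line bundles on $Y$. In particular only countably many $W$ occur.

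The map $\mathrm H^0(\ZZ)\to\mathrm H^0(\mathcal A)$ is an isomorphism. So $\Ss_-$ has no cohomology, that is, $\Ss_-\cong\OO(-1)$. The class of $E$ has non-zero image under \eqref{eq:surj}, so $\mathrm H^1(\Ss_+)\neq0$. Since $\Ss_+$ is a line bundle on $\CC P^1$, it has no sections. Thus $\Hy^0$ and $\Hy^2$ of $C(W^*,W)$ vanish, and \eqref{eq:chihalf} gives
\[
\dim\Hy^1(C(W^*,W))=d+t-2 .
\]

Therefore $L^\circ$ is covered by countably many holomorphic images of open subsets of $\CC P^{d+t-3}$. With \eqref{eq:n}, this gives
\[
2d+t-3=n\leqslant d+t-3 .
\]
By Lemma \ref{lem:genus} we have $d\geqslant0$. So $d=0$, the tuple $h$ is half-rigid, and $t=n+3\geqslant4$. Stability gives $\pardeg W<0$. By Lemma \ref{lem:degree}, the marking is supra-maximal and $W$ is the half used in Proposition \ref{prop:exist}. The two components have a point in common, so they coincide.
\end{proof}

\subsection{Proof of Theorems \ref{thm:real} and \ref{thm:quat}}\label{sec:proofs}

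\begin{proof}[Proof of Theorem \ref{thm:real}]
Part (3) is Proposition \ref{prop:exist}. The hypotheses and conclusions of (1) and (2) do not involve the moduli of the eigenvalues. By Lemma \ref{lem:gen}(2), we may therefore assume that $h$ is very generic.

In (1) we have $k=1$, and the only possible case, (A), is excluded by Proposition \ref{prop:AB}. In (2), Propositions \ref{prop:AB} and \ref{prop:C} leave only case (D), to which Proposition \ref{prop:D} applies.

It remains to prove uniqueness. The polynomial $P$ is unique, and a marking determines $W$. Two supra-maximal markings differ at an even number of places, by the parity condition. At each such place the two angles add up to $\pi$. So if the markings were distinct, their two sums of angles would add up to at least $2\pi$. This contradicts \eqref{eq:supra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quat}]
The first claim follows from Lemma \ref{lem:gen}(2), Lemma \ref{lem:skew} and Proposition \ref{prop:C}.

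Now let $h$ be very generic and half-rigid, and let $P$ be the unique admissible polynomial. By Lemma \ref{lem:skew} and (S1), every point with skew $Q$ is a rank two bundle $V$ on $Y_P\cong\CC P^1$, with lines at the $y_i$. As in \eqref{eq:pardeg}, parabolic degree zero means $\deg V=2(r-1)-\nu$.

Conversely, take such a $V$. The dual Higgs bundle corresponds to $V^*\otimes M$ for a line bundle $M$. It also has parabolic degree zero, so $\deg M=\deg V$ and $M\cong\det V$. The exterior product then defines a skew form $Q$, for which the lines are isotropic.

The proper invariant subbundles of $E$ are the line subbundles $W\subset V$. By \eqref{eq:pardeg}, their parabolic degree is $\deg W-\frac12\deg V+\sum\pm a_i$. So $E$ is stable exactly when $V$ is a stable parabolic bundle with weights $\pm a_i$. Since $\deg V\equiv\nu\pmod 2$, the Mehta--Seshadri theorem \cite{MS} identifies the space of such $V$ with the space of irreducible tuples in the statement. A reducible tuple would give a choice of $r$ eigenvalues of each $h_j$ with product $1$. So there is none, and the space is compact.
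\end{proof}

\section{Compact components in the relative character variety}\label{sec:rep}

\subsection{Proof of Corollary \ref{cor:forms}}

\begin{lemma}\label{lem:dense}
Let $h$ be generic with $\det h_j=1$, and suppose that some $h_j$ has a simple eigenvalue. Suppose also that no $h_j$ satisfies a non-trivial relation $\prod\xi^{u_\xi}=1$ between its distinct eigenvalues, with integers $u_\xi$ of sum zero. Then every representation of type $h$ is Zariski-dense in $\SL(N,\CC)$.
\end{lemma}

\begin{proof}
The Zariski closure of $\CC^*\langle h_j\rangle$ is the connected torus of all invertible matrices that are scalar on each eigenspace of $h_j$. So the Zariski closure of $\CC^*\rho(\Gamma)$ is connected. Its Lie algebra $\mathfrak g$ acts irreducibly and contains a projector $p$ of rank one.

Decompose $\mathfrak g$ under $\operatorname{ad}p$, and let $\mathfrak g'=\mathfrak g\cap\operatorname{Hom}(\operatorname{im}p,\ker p)$. The subspace $\operatorname{im}p+\mathfrak g'\operatorname{im}p$ is $\mathfrak g$-invariant, so $\mathfrak g'=\operatorname{Hom}(\operatorname{im}p,\ker p)$. By duality $\mathfrak g$ also contains $\operatorname{Hom}(\ker p,\operatorname{im}p)$. These two spaces generate $\mathfrak{sl}_N$.
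\end{proof}

The condition on relations only excludes countably many hypersurfaces in the space of moduli and arguments.

\begin{proof}[Proof of Corollary \ref{cor:forms}]
For $N$ odd, Theorem \ref{thm:real}(1) excludes $\SL(N,\RR)$. The compact form is clear, and $\SU(p,q)$, which includes $\SL(2,\RR)$, is treated in \cite{DT,TT}. For the other forms we use two classical families of rigid local systems; see \cite{Katz}.

The hypergeometric local systems have $s=3$ and multiplicities $(1^r)$, $(1^r)$, $(r-1,1)$, for $r\geqslant2$. Let $h_1$ and $h_2$ have $r$ non-real pairs each. Let $h_3$ have one non-real pair and a real eigenvalue of multiplicity $2r-2$. Then $h$ is even and half-rigid, and $t=2r+1$.

The Jordan--Pochhammer local systems have rank $r=s-1$ and multiplicities $(r-1,1)$ at each of the $s$ punctures. Let each $h_j$ have one non-real pair and a real eigenvalue of multiplicity $2r-2$. Then $h$ is even and half-rigid, and $t=s$.

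In both families, take the real eigenvalues positive and all the $\theta_i$ small, with exactly one $\xi_i$ in the lower half-plane. This marking is supra-maximal. For a general such choice with $\det h_j=1$, the tuple is very generic and satisfies Lemma \ref{lem:dense}. Theorem \ref{thm:real}(3) now gives (1) and (2).

For $\SL(r,\HH)$ with $r\geqslant2$, use the first family with all the $\theta_i$ close to $\pi/2$. Since $t\geqslant5$, the space of $\SU(2)$-tuples in Theorem \ref{thm:quat} is non-empty and has positive dimension.
\end{proof}

\subsection{Proof of Theorem \ref{thm:anosov}}

A representation of $\Gamma$ into $\GL(4,\CC)$ is \textbf{$2$-Anosov} if the ratio of the second and third singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. This is an open condition, invariant under conjugation \cite{BPS}. Since $\Gamma$ is torsion-free, it implies that $\rho$ is discrete and faithful. We show that our component shrinks to a $2$-Anosov representation as $\sum\theta_i$ tends to $\pi$.

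Choose positive numbers $\theta_1,\dots,\theta_6$ with sum $\pi$, linearly independent over $\mathbb Q$. Choose multiplicatively independent numbers $T_1,T_2,T_3\in[T,2T]$, where $T$ is large. For $0\leqslant\varepsilon<1$ put
\[
\xi_{2j-1}=T_j\,e^{\iu(1-\varepsilon)\theta_{2j-1}},\qquad \xi_{2j}=T_j^{-1}e^{\iu(1-\varepsilon)\theta_{2j}}\qquad(j=1,2,3),
\]
and then change the sign of $\xi_6$. Let $h_j^\varepsilon\in\SL(4,\RR)$ have the eigenvalues $\xi_{2j-1},\xi_{2j}$ and their conjugates. Conditions (G1) and (G2) hold. So a choice of eigenvalues that violates genericity must be a marking. If we conjugate the $\xi_i$ with $i\in I$, the product of the marking is
\begin{equation}\label{eq:product}
-\exp\Big(\iu(1-\varepsilon)\Big(\pi-2\sum_{i\in I}\theta_i\Big)\Big).
\end{equation}
This equals $1$ only if $\varepsilon=0$ and $I$ is empty or everything.

For $\varepsilon>0$, the tuple $h^\varepsilon$ is therefore very generic. It is even and half-rigid, and the marking $(\xi_i)$ is supra-maximal. Let $L_\varepsilon\cong\CC P^3$ be its compact component. For $\varepsilon=0$, Proposition \ref{prop:rigid} gives a unique representation $\sigma\colon\Gamma\to\GL(2,\CC)$ with the eigenvalues $\xi_i$.

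\begin{lemma}\label{lem:schottky}
For $T$ large, $\sigma\oplus\bar\sigma$ is $2$-Anosov.
\end{lemma}

\begin{proof}
Up to a unitary character, $\sigma$ takes values in $\SL(2,\CC)$. An irreducible pair in $\SL(2,\CC)$ is determined by the traces of its two elements and of their product. So we may assume that $c_1$ and $c_2$ act on the Riemann sphere by
\[
A(w)=x-\frac1w,\qquad B(w)=\frac{\zeta^2}{\zeta y-w}.
\]
Here $x,y$ are their traces and $\zeta$ is the larger eigenvalue of their product. The moduli of $x,y,\zeta$ lie in $[T/2,3T]$.

The map $A$ sends the exterior of $\{|w|\leqslant T^{-1/2}\}$ into $\{|w-x|\leqslant T^{1/2}\}$. The map $B$ sends the exterior of $\{|w|\geqslant T^{3/2}\}$ into a disc of radius $O(T^{-1/2})$ around $\zeta/y$. For large $T$ these four closed discs are disjoint, so $A$ and $B$ generate a Schottky group. Hence $u=\|\sigma(\gamma)\|$ grows exponentially in the word length. The singular values of $(\sigma\oplus\bar\sigma)(\gamma)$ are $u,u,u^{-1},u^{-1}$.
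\end{proof}

\begin{lemma}\label{lem:collapse}
Let $\varepsilon_m\to0$ and $[\rho_m]\in L_{\varepsilon_m}$. After passing to a subsequence and conjugating in $\GL(4,\CC)$, the representations $\rho_m$ converge to $\sigma\oplus\bar\sigma$.
\end{lemma}

\begin{proof}
The admissible polynomial $P$ depends only on the moduli of the eigenvalues, so it does not depend on $m$. By Simpson's interior estimate \cite[Lemma 2.7]{Sim92}, the norms of the Higgs fields for the harmonic metrics are uniformly bounded on compact subsets of $X\setminus D$. The equivariant harmonic maps are thus locally uniformly Lipschitz. We conjugate so that they agree at a base point. After passing to a subsequence, they converge locally uniformly and $\rho_m$ converges to a representation $\rho$.

Let $p_m$ be the orthogonal projection onto the subbundle $W$. By Lemma \ref{lem:degree}, $\pardeg W=-\varepsilon_m/2$. The Chern--Weil formula \cite[Lemma 3.2]{Sim88}, \cite[Section 6]{Sim90} gives
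\[
\int_{X\setminus D}\big(|\bar\partial p_m|^2+|[\Phi,p_m]|^2\big)=O(\varepsilon_m).
\]
Since $p_m$ is self-adjoint, its derivative for the flat connection also tends to zero in $L^2$. In the flat trivialization on the universal cover, the $p_m$ are locally uniformly bounded. By the Poincar\'e inequality, a subsequence converges in $L^2_{\mathrm{loc}}$ to a constant projection of rank two, which commutes with $\rho$.

So $\rho$ is a sum of two representations of rank two. The eigenvalues of each summand form a choice of two eigenvalues of each $h_j^0$ with product $1$. By (G2) and \eqref{eq:product}, they are the $\xi_i$ or the $\bar\xi_i$. By rigidity, $\rho\cong\sigma\oplus\bar\sigma$.
\end{proof}

By Lemmas \ref{lem:schottky} and \ref{lem:collapse} and the openness of the Anosov condition, every representation in $L_\varepsilon$ is $2$-Anosov once $\varepsilon>0$ is small enough. For all but countably many $\varepsilon$, Lemma \ref{lem:dense} applies to $h^\varepsilon$. This completes the proof of Theorem \ref{thm:anosov}. \qed

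\end{document}
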